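# Counterexamples to the Massey Vanishing Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mináč and Tân conjectured that a Massey product of degree one classes in the mod $p$ Galois cohomology of a field vanishes whenever it is defined. We show that this is false for every odd prime $p$, for both fourfold and fivefold products. It already fails for a product $\langle a,b,c,a\rangle$ over the function field of a complex surface.

## 1. Introduction

Let $p$ be a prime, $F$ a field with absolute Galois group $\Gamma_F$, and $\chi_1,\dots,\chi_n\in H^1(F,\mathbb Z/p)$. Let $U_{n+1}\subset \mathrm{GL}_{n+1}(\mathbb F_p)$ be the group of upper unitriangular matrices, and $\overline U_{n+1}$ its quotient by its centre. By Dwyer's theorem [Dw], the Massey product $\langle\chi_1,\dots,\chi_n\rangle\subset H^2(F,\mathbb Z/p)$

* is *defined* (non-empty) if and only if some continuous homomorphism $\Gamma_F\to\overline U_{n+1}$ has superdiagonal $(\chi_1,\dots,\chi_n)$;
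* *vanishes* (contains $0$) if and only if some continuous homomorphism $\Gamma_F\to U_{n+1}$ has this superdiagonal.

**Massey Vanishing Conjecture** (Mináč–Tân [MT1, MT2]). *For every field, every prime $p$ and every $n\ge3$, a defined product $\langle\chi_1,\dots,\chi_n\rangle$ vanishes.*

### Previous results

The conjecture is known in the following cases.

* For $n=3$, all $p$ and all fields, by Matzri, Efrat–Matzri and Mináč–Tân [Ma, EM, MT2], following Hopkins–Wickelgren [HoW].
* For $n=4$, $p=2$ and all fields, by Merkurjev–Scavia. They first treated the products $\langle a,b,c,a\rangle$ [MS1], and then the general case [MS2].
* For number fields and all $n$ and $p$, by Harpaz–Wittenberg [HaW], following [GMT].
* For some other classes of fields, such as those of virtual cohomological dimension at most $1$ [PS].

See [PQ] for a recent account. The non-formality examples of [GMT, MS1, MS3] are Massey products that are *not defined*, so they do not contradict the conjecture.

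### New results

**Theorem A.** *Let $p$ be an odd prime and $n\in\{4,5\}$. Let $k_0$ be any field of characteristic different from $p$, and $V$ a faithful finite-dimensional representation of $\overline U_{n+1}$ over $k_0$. Put $K=k_0(V)^{\overline U_{n+1}}$, and let $\chi_1,\dots,\chi_n$ be the superdiagonal entries of $\Gamma_K\to\overline U_{n+1}$. Then $\langle\chi_1,\dots,\chi_n\rangle$ is defined and does not vanish.*

Together with [MS2], this settles the fourfold case: it holds for all fields if and only if $p=2$.

**Theorem B.** *For every odd prime $p$ there are a smooth projective complex surface $S$ and classes $a,b,c\in H^1(S,\mathbb Z/p)$ such that $\langle a,b,c,a\rangle$ is defined over $\mathbb C(S)$ but does not vanish. It does not vanish over any finite extension of degree prime to $p$.*

Thus the vanishing theorem of [MS1] fails at every odd prime. Passing to a Sylow subgroup gives a counterexample whose absolute Galois group is a pro-$p$ group of cohomological dimension $2$. This dimension is the smallest possible, since Massey products lie in $H^2$.

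We do not decide the cases $p=2$, $n\ge5$, or $p$ odd, $n\ge 6$.

### The method

Let a finite group $G$ act on a factorial ring $R$, and suppose that $G$ contains elements with $[\alpha,[\beta,\gamma]]=\tau^p$. A homomorphism to $U_5$ from the absolute Galois group of $\mathrm{Frac}(R)^G$, with suitable superdiagonal, cannot respect this relation. It must therefore ramify at some primes of $R$, and Kummer theory shows that a certain weighted sum over these primes is non-zero.

We group the primes by their inertia. The corner entry of $U_5$ forces $G$ to move each relevant group, and the contributions then cancel orbit by orbit.

The use of factoriality and semi-invariants is inspired by the computations of negligible cohomology in [GM, MS4]. The outer action on conjugacy classes of unitriangular matrices also plays a central role in [HaW].

**Conventions.** From now on $p$ is odd, so that
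$$\sum_{i\in\mathbb F_p}(r+si)=0\qquad\text{for all }r,s\in\mathbb F_p.\tag{1}$$
The field $k$ is algebraically closed of characteristic different from $p$, and $\zeta\in k$ is a primitive $p$-th root of unity. We write $[g,h]=ghg^{-1}h^{-1}$ and $e_{ij}=1+E_{ij}$. Homomorphisms of profinite groups are continuous.

## 2. A commutator relation and ramification

### 2.1. The setting

Let $R$ be a finitely generated factorial $k$-algebra with $R^\times=k^\times$, for example a polynomial ring. Let a finite $p$-group $G$ act faithfully on $R$ by $k$-algebra automorphisms. Put
$$L=\mathrm{Frac}(R),\qquad F=L^G,\qquad \Gamma=\Gamma_F.$$

Let $\pi\colon G\to B$ be a surjection onto an $\mathbb F_p$-vector space. We regard linear forms on $B$ as characters of $G$ and of $\Gamma$. For a subspace $H\subset B$, let $G_H\subset G$ and $\Gamma_H\subset\Gamma$ be its preimages. In particular $G_0=\ker\pi$. We make two assumptions.

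**(R)** We are given $\alpha,\beta,\gamma\in G$ and $\tau\in G_0$ with $[\alpha,[\beta,\gamma]]=\tau^p$.

**(N)** For each $\sigma\in G$, acting by conjugation, $1+\sigma+\dots+\sigma^{p-1}$ kills the image of $[G,G]$ in $G_0^{\mathrm{ab}}$.

If $u\in\Gamma$ fixes $f\in L^\times$, define $(u,f)\in\mathbb F_p$ by $u(\sqrt[p]f)=\zeta^{(u,f)}\sqrt[p]f$. Then $(gug^{-1},gf)=(u,f)$ for all $g\in\Gamma$.

Choose lifts $\tilde\alpha,\tilde\beta,\tilde\gamma,\tilde\tau\in\Gamma$ and set
$$w=[\tilde\alpha,[\tilde\beta,\tilde\gamma]]\,\tilde\tau^{-p},\qquad \nu(f)=(w,f).$$
By (R) we have $w\in\Gamma_L$. So $\nu\colon L^\times/k^\times\to\mathbb F_p$ is a homomorphism.

An element $f\in L^\times$ is a *semi-invariant* of $G_H$ with character $\psi\colon G_H\to k^\times$ if $gf=\psi(g)f$ for all $g\in G_H$. In that case $\nu(gf)$ depends only on the class of $g\in G$ in $B/H$.

**Lemma 1.** *Suppose that $H$ contains $\pi(\alpha)$, or contains both $\pi(\beta)$ and $\pi(\gamma)$. If $f$ is a semi-invariant of $G_H$ with character $\psi$, then*
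$$\zeta^{\nu(gf)}=\psi(g^{-1}\tau g)^{-1}\qquad\text{for all }g\in G.$$

*Proof.* Replacing $f$ by $gf$, we may assume $g=1$. The map $\tilde\psi(u)=u(\sqrt[p]f)/\sqrt[p]f$ is a character $\Gamma_H\to k^\times$ with $\tilde\psi^p=\psi$.

The element $[\tilde\alpha,[\tilde\beta,\tilde\gamma]]$ lies in $[\Gamma_H,\Gamma_H]$. In the first case, this is because $\tilde\alpha$ and $[\tilde\beta,\tilde\gamma]$ lie in $\Gamma_H$. In the second, it is because $[\tilde\beta,\tilde\gamma]$ lies in $[\Gamma_H,\Gamma_H]$, which is normal in $\Gamma$. Hence $\zeta^{\nu(f)}=\tilde\psi(w)=\tilde\psi(\tilde\tau)^{-p}=\psi(\tau)^{-1}$. ∎

**Lemma 2.** *Let $H\subset B$ be a hyperplane and $\sigma\in G\setminus G_H$. Let $f$ be a semi-invariant of $G_H$ that is fixed by $[G,G]$. Then*
$$\sum_{i\in\mathbb F_p}\nu(\sigma^if)=\sum_{i\in\mathbb F_p}i\,\nu(\sigma^if)=0.$$

*Proof.* The character of $f$ extends to $G$, because $k^\times$ is divisible. By Hilbert's Theorem 90, the extension is the character of a semi-invariant $f_0$ of $G$. Both sums vanish for $f_0$, by (1). Dividing $f$ by $f_0$, we may assume that $G_H$ fixes $f$.

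Define homomorphisms $S,S'\colon\Gamma_H\to\mathbb F_p$ by
$$S(u)=\sum_i(u,\sigma^if),\qquad S'(u)=\sum_i i\,(u,\sigma^if).$$
The map $S$ is the restriction of the Kummer character of $\prod_i\sigma^if\in F^\times$. So it vanishes on $w$ and on $\xi=[\tilde\beta,\tilde\gamma]$.

Let $\ell$ be the linear form with kernel $H$ and $\ell(\sigma)=1$. Shifting the index gives $S'(gug^{-1})=S'(u)+\ell(g)S(u)$ for $g\in\Gamma$ and $u\in\Gamma_H$. Since $\xi,\tilde\tau\in\Gamma_H$, we obtain
$$S'(w)=S'(\tilde\alpha\xi\tilde\alpha^{-1})-S'(\xi)-pS'(\tilde\tau)=\ell(\alpha)S(\xi)=0.\qquad∎$$

**Lemma 3.** *Let $H'\subset B$ have codimension $2$, and let $f$ be a semi-invariant of $G_{H'}$. For every non-constant affine function $\lambda\colon B/H'\to\mathbb F_p$,*
$$\sum_{\sigma\in B/H'}\lambda(\sigma)\,\nu(\sigma f)=0.$$

*Proof.* Let $H\supset H'$ be the kernel of the linear part of $\lambda$, and choose $\sigma'\in G_H\setminus G_{H'}$. The element $f'=\prod_{j=0}^{p-1}\sigma'^jf$ is a semi-invariant of $G_H$.

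If $\psi$ is the character of $f$, then $h\in[G,G]$ multiplies $f'$ by $\prod_j\psi(\sigma'^{-j}h\sigma'^j)$. This equals $1$ by (N). The sum in the statement is $\sum_{\sigma\in B/H}\lambda(\sigma)\nu(\sigma f')$, which vanishes by Lemma 2. ∎

### 2.2. Inertia types

Let $Q\subset U_5$ be the subgroup of matrices with zero superdiagonal. It has exponent $p$, since $(g-1)^3=0$ for $g\in Q$. Its image $M$ in $\overline U_5$ is an $\mathbb F_p$-vector space with coordinates
$$x=(x_1,x_2,x_3)=(g_{13},g_{24},g_{35}),\qquad y_1=g_{14},\qquad y_2=g_{25}.$$

Conjugation by a matrix with superdiagonal $(a_1,a_2,a_3,a_4)$ fixes $x$ and sends $y_i$ to $y_i+\ell_i$, where
$$\ell_1=x_2a_1-x_1a_3,\qquad \ell_2=x_3a_2-x_2a_4.\tag{2}$$
If $x(g)=0$, it changes only the corner entry of $g$, by
$$g_{15}\longmapsto g_{15}+y_2a_1-y_1a_4.\tag{3}$$

The *type* of $g\in Q$ is its image in $M$ if $x(g)\ne0$, and is $g$ itself if $x(g)=0$. Conjugate elements of $Q$ have the same type. Let $\Omega$ be the set of types other than that of the identity. Each $t\in\Omega$ has an image $\bar t\in M$, and hence coordinates $x(t)$, $y_1(t)$, $y_2(t)$.

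Now let $a_1,\dots,a_4$ be linear forms on $B$ with
$$(a_i(\beta))_i=(0,1,0,0),\qquad (a_i(\gamma))_i=(0,0,1,0).$$
Formulas (2) and (3) define actions of $B$ on $M$ and on $\Omega$.

Suppose that $\rho\colon\Gamma\to U_5$ has superdiagonal $(a_1,\dots,a_4)$. Then $\rho(\Gamma_L)\subset Q$. Write $\bar\rho$ for the induced map to $\overline U_5$.

Let $P$ run over the prime elements of $R$, up to units. In an inertia subgroup of $\Gamma_L$ at $P$, choose $\iota_P$ with $(\iota_P,P)=1$. The maximal pro-$p$ quotient of this inertia group is $\mathbb Z_p$, and $Q$ has exponent $p$. So $\rho(\iota_P)$ is well defined up to conjugacy in $Q$. We call its type the *type of $P$*.

Only finitely many $P$ ramify, so for $t\in\Omega$ we can put
$$f_t=\prod_{P\text{ of type }t}P.$$
For $g\in\Gamma$ we may take $\iota_{gP}=g\iota_Pg^{-1}$. Since $R^\times=k^\times$, it follows that
$$g f_t\in k^\times f_{\pi(g)t}\qquad(g\in G).\tag{4}$$
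In particular, $f_t$ is a semi-invariant of $G_H$, where $H$ is the stabilizer of $t$ in $B$.

**Proposition 4.** *In this situation,*
$$\sum_{t\in\Omega}y_1(t)\,\nu(f_t)=a_1(\alpha),\qquad \sum_{t\in\Omega}y_2(t)\,\nu(f_t)=-a_4(\alpha).$$

*Proof.* The primes $P$ form a basis of $L^\times/L^{\times p}$. By Kummer theory there are $m_P\in M$, almost all zero, such that $\bar\rho(u)=\sum_P(u,P)\,m_P$ for all $u\in\Gamma_L$. Taking $u=\iota_P$ gives $m_P=\bar\rho(\iota_P)$. Therefore
$$\bar\rho(w)=\sum_{t\in\Omega}\nu(f_t)\,\bar t.$$

We now compute $\bar\rho(w)$ directly. We have $\rho(\tilde\tau)\in Q$, so $\rho(\tilde\tau)^p=1$. The commutator $\rho([\tilde\beta,\tilde\gamma])$ lies in $Q$ and has $x=(0,1,0)$. By (2), its commutator with $\rho(\tilde\alpha)$ has
$$x=0,\qquad y_1=a_1(\alpha),\qquad y_2=-a_4(\alpha).\tag{5}$$
These are the coordinates of $\bar\rho(w)$. ∎

## 3. Fourfold products

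Let $U'\subset\overline U_5$ be the subgroup of matrices whose superdiagonal has the form $(a,b,c,a)$. Let $B=\mathbb F_p^3$, with coordinates $a,b,c$. Put
$$\alpha=e_{12}e_{45},\qquad\beta=e_{23},\qquad\gamma=e_{34}.$$
The element $\epsilon=[\alpha,[\beta,\gamma]]=e_{14}e_{25}^{-1}$ is central of order $p$ in $U'$.

Let $\langle\tau\rangle$ be cyclic of order $p^2$, and define the group of order $p^9$
$$G=\bigl(U'\times\langle\tau\rangle\bigr)\big/\bigl\langle(\epsilon,\tau^{-p})\bigr\rangle.$$
Let $\pi=(a,b,c)\colon G\to B$, with $\pi(\tau)=0$.

Then (R) holds, and $\tau$ is central. Condition (N) also holds. Indeed $[G,G]\subset M$, and on $M$ we have $(\sigma-1)^2=0$, so that
$$1+\sigma+\dots+\sigma^{p-1}=p+\tbinom p2(\sigma-1)=0.$$

**Theorem 5.** *Let this group $G$ act on a ring $R$ as in §2.1. Then $\langle a,b,c,a\rangle$ is defined over $F=\mathrm{Frac}(R)^G$. It does not vanish over $F$, nor over any finite separable extension of $F$ of degree prime to $p$.*

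*Proof.* **The product is defined.** Let $K\supset k$ be any field with a homomorphism $\Gamma_K\to G$. The group $U'\times\langle\tau\rangle$ is the fibre product of $G$ and $\mathbb Z/p^2$ over $G/U'\cong\mathbb Z/p$. By Kummer theory, every homomorphism $\Gamma_K\to\mathbb Z/p$ lifts to $\mathbb Z/p^2$. So $\Gamma_K\to G$ lifts to $U'\times\langle\tau\rangle$. Projecting to $U'$ gives a homomorphism $\rho_0\colon\Gamma_K\to\overline U_5$ with superdiagonal $(a,b,c,a)$.

**The product does not vanish over $F$.** Suppose that $\rho\colon\Gamma\to U_5$ has superdiagonal $(a,b,c,a)$. Put $y=y_1-y_2$. By Proposition 4,
$$\sum_{t\in\Omega}y(t)\,\nu(f_t)=2\ne0.\tag{6}$$

We show, using only (4), that every $B$-orbit in $\Omega$ contributes $0$ to this sum. Fix $t\in\Omega$. By (2),
$$\ell_1=x_2a-x_1c,\qquad \ell_2=x_3b-x_2a,\qquad y(\sigma t)=y(t)+(\ell_1-\ell_2)(\sigma).$$

*Case 1: $\ell_1$ and $\ell_2$ are linearly independent.* The stabilizer of $t$ is $\ker\ell_1\cap\ker\ell_2$. The orbit contributes $0$ by Lemma 3.

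*Case 2: $x\ne0$, and $\ell_1,\ell_2$ are dependent.* Up to sign, the $2\times2$ minors of $(\ell_1,\ell_2)$ are $x_1x_2$, $x_1x_3$ and $x_2x_3$. So exactly one $x_i$ is non-zero, and the stabilizer of $t$ is $\ker a$, $\ker b$ or $\ker c$.

The first of these contains $\pi(\beta)$ and $\pi(\gamma)$, and the other two contain $\pi(\alpha)$. Since $\tau$ is central, Lemma 1 shows that $\nu(f_t)$ is constant along the orbit. The orbit has $p$ elements and $y$ is affine on it. It contributes $0$ by (1).

*Case 3: $x=0$.* Then $y$ is constant along the orbit, and we may assume $y(t)\ne0$. By (3), $\sigma\in B$ changes the corner entry of $t$ by $-y(t)a(\sigma)$. So the stabilizer of $t$ is $\ker a$. By Lemma 1, $\nu(f_t)$ is again constant along the orbit. The contribution is a sum of $p$ equal terms, hence $0$.

This contradicts (6).

**Extensions of degree prime to $p$.** Let $F'/F$ be separable of degree $d$ prime to $p$. Suppose that $\rho\colon\Gamma_{F'}\to U_5$ has superdiagonal $(a,b,c,a)$. The algebra $L'=L\otimes_FF'$ is a field, Galois over $F'$ with group $G$.

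Each valuation $P'$ of $L'$ above a prime $P$ of $R$ has a type, defined as in §2.2 using a uniformizer at $P'$. Let $d(P')$ be its residue degree over $P$, and put
$$f_t=\prod_{P'\text{ of type }t}P^{\,d(P')}\in R.$$
These elements satisfy (4). Under Kummer theory, corestriction corresponds to the norm. Therefore
$$\mathrm{cor}_{L'/L}\bigl(\bar\rho|_{\Gamma_{L'}}\bigr)=\sum_t(\,\cdot\,,f_t)\,\bar t\qquad\text{in }\mathrm{Hom}(\Gamma_L,M).$$

Take $\rho_0\colon\Gamma\to\overline U_5$ as in the first step. The map $\bar\rho\rho_0^{-1}$ is a $1$-cocycle $\Gamma_{F'}\to M$. Let $\kappa\colon\Gamma\to M$ be a cocycle representing its corestriction. Then
$$\kappa|_{\Gamma_L}=\sum_t(\,\cdot\,,f_t)\,\bar t-d\,\rho_0|_{\Gamma_L}.$$

The cocycle $\kappa$ defines a homomorphism $\Gamma\to M\rtimes B$. The target has nilpotency class $2$, and $\tilde\tau$ maps into $M$. Hence $\kappa(w)=0$. The computation (5) also applies to $\rho_0(w)$, so
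$$\sum_t y(t)\,\nu(f_t)=2d\ne0.$$
Cases 1–3 give the same contradiction as before. ∎

The corner entry is used only in Case 3. For a homomorphism to $\overline U_5$, the inertia elements with $x=0$ are fixed by $B$, and they account for the non-zero sum.

## 4. Fivefold products

Let $B=\mathbb F_p^5$, with coordinates $a_1,\dots,a_5$ given by the superdiagonal of $\overline U_6$.

Let $T$ be the free $\mathbb Z/p^2$-module with basis $(\tau_i)_{i\in\mathbb F_p}$, written multiplicatively, and let $T^p$ be its subgroup of $p$-th powers. Let $g\in\overline U_6$ act on $T$ by $\tau_i\mapsto\tau_{i+a_4(g)}$.

In $\overline U_6$, the element $e_{15}$ is central and $ge_{14}g^{-1}=e_{14}e_{15}^{-a_4(g)}$. So the homomorphism
$$\phi\colon T^p\to\langle e_{14},e_{15}\rangle,\qquad \tau_i^p\mapsto e_{14}e_{15}^{-i}$$
is equivariant. Its image acts trivially on $T$. We may therefore define
$$G=(T\rtimes\overline U_6)\big/\{h\,\phi(h)^{-1}:h\in T^p\}.$$
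This group contains $\overline U_6$. Let $\pi\colon G\to B$ be the superdiagonal, with $\pi(\tau_i)=0$. The element
$$\eta=\prod_{i\in\mathbb F_p}\tau_i$$
is central in $G$, and $\eta^p=1$ by (1).

Condition (R) holds with $\alpha=e_{12}$, $\beta=e_{23}$, $\gamma=e_{34}$ and $\tau=\tau_0$.

To check (N), note that $[G,G]$ is generated by the matrices with zero superdiagonal and the elements $\tau_i\tau_{i+1}^{-1}$. Both $e_{15}=[e_{13},e_{35}]$ and $e_{26}=[e_{24},e_{46}]$ are trivial in $G_0^{\mathrm{ab}}$. So the image of these matrices in $G_0^{\mathrm{ab}}$ is killed by $p$ and by $(\sigma-1)^2$, hence by $1+\sigma+\dots+\sigma^{p-1}$. This operator sends $\tau_i\tau_{i+1}^{-1}$ to $1$ if $a_4(\sigma)\ne0$, and to $e_{15}$ otherwise. This proves (N).

**Theorem 6.** *Let this group $G$ act linearly and faithfully on $R=k[X_1,\dots,X_m]$. Then $\langle a_1,\dots,a_5\rangle$ is defined over $F=\mathrm{Frac}(R)^G$ and does not vanish.*

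We need one more lemma.

**Lemma 7.** *Let $K\supset k$ be a field, $0\ne\delta\in H^2(K,\mathbb Z/p)$ and $0\ne h\in K[z_1,\dots,z_m]$. Suppose that $\delta$ vanishes in the residue field of every height one prime containing $h$. Then for any positive integer weights $d_1,\dots,d_m$, the weighted degree $d$ of $h$ is divisible by $p$.*

*Proof.* Let $q_i(y)=\sum_{l=0}^{d_i}c_{il}y^l$, with indeterminate coefficients, and let $K_1=K(c_{il})$. The polynomial $h(q_1(y),\dots,q_m(y))\in K_1[y]$ has degree exactly $d$. Let $y_0$ be a root.

The field $K_1(y_0)$ is generated over $K$ by $y_0$, the $c_{il}$ with $l\geq1$, and the $q_i(y_0)$. So the $q_i(y_0)$ generate a field of transcendence degree at least $m-1$ over $K$. The kernel of the map $K[z]\to K_1(y_0)$, $z_i\mapsto q_i(y_0)$, is thus a height one prime containing $h$.

Hence $\delta$ vanishes over $K_1(y_0)$. It does not vanish over the purely transcendental extension $K_1$. By restriction and corestriction, $p$ divides $[K_1(y_0):K_1]$. So every irreducible factor of our polynomial has degree divisible by $p$. ∎

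*Proof of Theorem 6.* **Step 1: the product is defined.** The group $T\rtimes\overline U_6$ is the fibre product of $G$ and $T\rtimes\mathbb F_p$ over $(T/T^p)\rtimes\mathbb F_p$, where the map to $\mathbb F_p$ is $a_4$. By Shapiro's lemma and Kummer theory, $H^1(\Gamma,T)\to H^1(\Gamma,T/T^p)$ is surjective. So $\Gamma\to G$ lifts to $T\rtimes\overline U_6$, and we project to $\overline U_6$.

**Step 2: reduction to one kind of orbit.** Suppose that $\rho\colon\Gamma\to U_6$ has superdiagonal $(a_1,\dots,a_5)$. Apply §2.2 to its upper left $5\times5$ block. By Proposition 4,
$$\sum_{t\in\Omega}y_1(t)\,\nu(f_t)=1.$$
We show again that every orbit contributes $0$.

* If $\ell_1$ and $\ell_2$ are independent, Lemma 3 applies.
* Suppose that $x\ne0$ and $\ell_1,\ell_2$ are dependent. They involve disjoint sets of variables, so one of them is zero, and $x_2=0$. The stabilizer is $\ker a_3$ or $\ker a_2$, and it contains $\pi(\alpha)$. The orbit is traversed by the powers of $e_{34}$ or $e_{23}$ respectively, which commute with $\tau$. Lemma 1 and (1) give contribution $0$.
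* If $x=0$ and $y_1=0$, the contribution is $0$.
* Suppose that $x=0$ and $y_1y_2\ne0$. The stabilizer $\ker(y_2a_1-y_1a_4)$ contains $\pi(\beta)$ and $\pi(\gamma)$. The orbit is traversed by the powers of $e_{12}$, which commutes with $\tau$. Lemma 1 and (1) give contribution $0$.

Each remaining orbit consists of the types
$$t_j=1+r(E_{14}+jE_{15}),\qquad j\in\mathbb F_p,$$
for a fixed $r\ne0$. Their stabilizer is $H=\ker a_4$. Let $\psi_j$ be the character of $G_H$ on $f_{t_j}$. Applying Lemma 1 to the powers of $e_{45}$ gives, for each $j$,
$$\zeta^{\sum_i\nu(f_{t_i})}=\psi_j(\eta)^{-1}.$$
It therefore suffices to find one $j$ with $\psi_j(\eta)=1$.

**Step 3: a constant Brauer class.** The elements $s_1=e_{23}e_{34}$ and $s_2=e_{56}$ generate a subgroup $A\cong(\mathbb Z/p)^2$ of $G_H$. Choose the coordinates $X_i$ to be eigenvectors for $A$ and $\eta$.

Let $A$ act on the rational function field $K'=k(v_1,v_2)$, with $s_i$ multiplying $v_i$ by $\zeta$ and fixing the other variable. Put $K=k(v_1^p,v_2^p)$. Multiplying each $X_i$ by a monomial in $v_1,v_2$ gives $A$-invariant variables $z_i$. Then
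$$K'\otimes_kR=K'[z],\qquad E:=K(z)=L(v_1,v_2)^A\supset F.$$

On $\Gamma_E$, the superdiagonal of $\rho$ is $(0,b_1,b_1,0,b_2)$, where $b_i\in H^1(K,\mathbb Z/p)$ is the Kummer character of $v_i^p$. Note that $b_1\cup b_2\neq0$.

Since $\rho_{45}=0$ on $\Gamma_E$, the entries $\rho_{35}$ and $\rho_{46}$ are characters of $\Gamma_E$. The homomorphism property at the entries $(2,5)$ and $(3,6)$ gives
$$b_1\cup\rho_{35}=0,\qquad b_1\cup\rho_{46}+\rho_{35}\cup b_2=0\qquad\text{in }H^2(E,\mathbb Z/p).$$

Put $\theta=b_1\cup\rho_{46}$, and let $\mathfrak p$ be a height one prime of $K[z]$. If $b_1$ vanishes in the residue field of $\mathfrak p$, then the residue of $\theta$ at $\mathfrak p$ is zero. Otherwise, the first relation shows that $\rho_{35}$ is unramified at $\mathfrak p$, and the second shows that the residue of $\theta$ is again zero.

Thus $\theta$ is unramified on $\mathbb A^m_K$. By purity and homotopy invariance for the $p$-torsion of the Brauer group [CTS, §§3.7, 6.1], it comes from $H^2(K,\mathbb Z/p)$. Since $b_1\cup b_2\ne0$, we can fix $j$ such that
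$$\delta=\theta+j\,b_1\cup b_2\in H^2(K,\mathbb Z/p)$$
is non-zero. Over $E$ we have $\delta=b_1\cup(\rho_{46}+jb_2)$.

**Step 4: primes of type $t_j$ split $\delta$.** Since $f_{t_j}$ is a semi-invariant of $A$, multiplying it by a monomial in $v_1,v_2$ gives a polynomial $h\in K[z]$. The polynomials $h$ and $f_{t_j}$ have the same exponent vectors.

Let $\mathfrak p$ be a height one prime of $K[z]$ containing $h$, with decomposition group $D\subset\Gamma_E$. The extension $K'[z]/K[z]$ is étale, and primes of $R$ remain prime in $K'[z]$. So a prime of $K'[z]$ above $\mathfrak p$ is generated by a prime $P$ of $R$ of type $t_j$, and the inertia subgroup of $D$ contains an element $\iota$ with $(\iota,P)=1$.

The matrix $\rho(\iota)$ has zero superdiagonal and upper left block $t_j$. It is central in $\rho(D)$, because $\rho$ is tamely ramified and $k$ is algebraically closed.

Put $X=\rho(\iota)-1$. Its only possibly non-zero entries are $X_{14}=r$, $X_{15}=rj$, and $X_{i6}$ for $i\le4$. Let $g\in D$ and $Y=\rho(g)-1$, so that $Y_{12}=0$. The entries $(3,6)$, $(2,6)$ and $(1,6)$ of the equation $YX=XY$ read
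$$b_1(g)X_{46}=0,\qquad b_1(g)X_{36}+Y_{24}X_{46}=0,$$
$$Y_{13}X_{36}+Y_{14}X_{46}=r\bigl(\rho_{46}(g)+jb_2(g)\bigr).$$

If $b_1|_D\ne0$, the first two equations give $X_{46}=X_{36}=0$. The third then gives $(\rho_{46}+jb_2)|_D=0$. So $\delta|_D=0$, whether or not $b_1|_D$ vanishes. Inflation from the Galois group of the residue field to $D$ is injective on $H^2(-,\mathbb Z/p)$. Hence $\delta$ vanishes in the residue field of $\mathfrak p$.

Finally, write $\eta X_i=\zeta^{d_i}X_i$ with $d_i\ge1$. By Lemma 7, the weighted degree $d$ of $h$, which equals that of $f_{t_j}$, is divisible by $p$. Looking at a monomial of $f_{t_j}$ of weighted degree $d$, we get $\psi_j(\eta)=\zeta^d=1$, as required in Step 2. ∎

## 5. Proofs of the main theorems

### Proof of Theorem A

The product is defined by construction. Let $V^\circ\subset V$ be the open set on which $\overline U_{n+1}$ acts freely. Suppose that the product vanishes. The corresponding homomorphism $\Gamma_K\to U_{n+1}$ factors through $\pi_1(W)$ for some dense open $W\subset V^\circ/\overline U_{n+1}$.

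Let $k$ be an algebraic closure of $k_0$. Apply Theorem 5 or Theorem 6 to the polynomial ring on the regular representation of $G$. This gives a field $F\supset k$ and a homomorphism $\rho_0\colon\Gamma_F\to\overline U_{n+1}$ whose superdiagonal does not lift to $U_{n+1}$.

The torsor $V^\circ\to V^\circ/\overline U_{n+1}$ is versal [GMS, Part I, §5]. Explicitly, the twist of $V$ by $\rho_0$ is an affine space over $F$ by Hilbert's Theorem 90, so its $F$-points are dense. Hence the torsor defined by $\rho_0$ is the fibre at some point of $W(F)$. The resulting composite $\Gamma_F\to\pi_1(W)\to U_{n+1}$ has the same superdiagonal as $\rho_0$, a contradiction. ∎

### Proof of Theorem B

We need a surface with a factorial homogeneous coordinate ring. The next lemma combines the Godeaux–Serre construction with a Noether–Lefschetz theorem (compare [RS]). We include the standard infinitesimal proof, following [CGGH].

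**Lemma 8.** *For every finite group $G$ there are a complex representation $V$ and a smooth $G$-stable complete intersection surface $Y\subset\mathbb P(V)$ such that $G$ acts freely on $Y$ and $\mathrm{Pic}(Y)=\mathbb Z\cdot\mathcal O(1)$.*

*Proof.* By [Se, Proposition 15], there is a smooth $G$-stable complete intersection threefold $X\subset\mathbb P(V)$ on which $G$ acts freely. By the Lefschetz theorem, $\mathrm{Pic}(X)=\mathbb Z\cdot\mathcal O(1)$, and $H^1(X,\Omega_X)$ is spanned by the hyperplane class.

Let $q\colon X\to X/G$ be the quotient map and $\mathcal L$ a very ample line bundle on $X/G$. Put $\mathcal N=q^*\mathcal L^d$ and $W=H^0(X/G,\mathcal L^d)$. For $d$ large, the following hold.

1. The map $W\otimes H^0(X,K_X\otimes\mathcal N)\to H^0(X,K_X\otimes\mathcal N^2)$ is surjective, by Castelnuovo–Mumford regularity applied to $q_*K_X$.
2. $H^2(X,\Omega_X\otimes\mathcal N^{-1})=0$, by Serre duality and Serre vanishing.

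Let $Y\subset X$ be the zero locus of a very general element of $W$. It is $G$-stable, smooth, and a complete intersection.

By adjunction, Kodaira vanishing and property 1, the map $W\otimes H^0(Y,K_Y)\to H^0(Y,K_Y\otimes\mathcal N)$ is surjective. By Serre duality, an element of $H^2(Y,\mathcal N^{-1})$ is therefore zero if its product with every $s\in W$ is zero in $H^2(Y,\mathcal O_Y)$.

Let $\lambda\in H^1(Y,\Omega_Y)$ be the class of a line bundle. Let $\partial\lambda\in H^2(Y,\mathcal N^{-1})$ be its image under the connecting map of
$$0\to\mathcal N^{-1}|_Y\to\Omega_X|_Y\to\Omega_Y\to0.$$
Since $Y$ is very general, $\lambda$ remains of type $(1,1)$ when $Y$ is deformed in any direction $s\in W$. The first-order obstruction to this is the product of $\lambda$ with the Kodaira–Spencer class of $s$, which is $\pm s\cdot\partial\lambda$. Hence $\partial\lambda=0$.

By property 2, $\lambda$ then comes from $H^1(X,\Omega_X)$, so it is a complex multiple of the hyperplane class. By the Lefschetz theorem, $Y$ is simply connected and the hyperplane class is indivisible in $H^2(Y,\mathbb Z)$. The lemma follows. ∎

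Apply Lemma 8 to the group $G$ of §3, and let $R$ be the homogeneous coordinate ring of $Y$. Since $Y$ is a smooth complete intersection, $R$ is normal. Its class group is $\mathrm{Pic}(Y)/\mathbb Z\mathcal O(1)=0$ [Ha, Exercises II.6.3 and II.8.4]. So $R$ is factorial, $R^\times=\mathbb C^\times$, and $G$ acts faithfully on $R$.

Put $S=Y/G$. The étale $G$-cover $Y\to S$ gives classes $a,b,c\in H^1(S,\mathbb Z/p)$. By the first step of the proof of Theorem 5, the product $\langle a,b,c,a\rangle$ is defined over $\mathbb C(S)$.

The field $F=\mathrm{Frac}(R)^G$ contains $\mathbb C(S)$. If $K/\mathbb C(S)$ is finite of degree prime to $p$, then some field factor of $K\otimes_{\mathbb C(S)}F$ has degree prime to $p$ over $F$. By Theorem 5 the product does not vanish over that factor. Hence it does not vanish over $K$. ∎
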